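\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=0mm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\Ult}{Ult}
\newcommand{\pw}{\mathcal P}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\bA}{\mathbb A}
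\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bJ}{\mathbb J}
\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\zfc}{\mathrm{ZFC}}
\newcommand{\gch}{\mathrm{GCH}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nobreak\smallskip\noindent\ignorespaces}

\title{Presaturated ideals on $\omega_2$ from a supercompact cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We force a normal presaturated ideal on $\omega_2$, that is, a precipitous ideal whose quotient forcing preserves $\omega_3$, from less than a supercompact cardinal. The construction works at the successor of any uncountable regular cardinal, and with a second supercompact cardinal it gives such an ideal on $\aleph_{\omega+1}$. The earlier constructions of presaturated ideals on successor cardinals above $\omega_1$, which go back to Kunen, Laver and Magidor, use at least an almost huge cardinal. The ideals obtained here are not saturated.
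\end{abstract}

\section{Introduction}

Generic embeddings with critical point $\omega_1$ have repeatedly turned out to be weaker than their first constructions suggested. Kunen~\cite{Kunen} obtained a saturated ideal on $\omega_1$ from a huge cardinal. Foreman, Magidor and Shelah~\cite{FMS} needed only a supercompact cardinal, and Shelah later needed only a Woodin cardinal. Recently Mohammadpour and Sargsyan~\cite{MS} forced over a Nairian model to get dense ideals on $\pw_{\omega_1}(\kappa)$ for all uncountable regular $\kappa$, which puts that theory below a Woodin limit of Woodin cardinals.

For critical point $\omega_2$ there has been no such development. The basic result is still the following.

\begin{theorem}[Kunen, Laver, Magidor; see~\cite{ForemanHB}]\label{thm:KLM}
If $\mu$ is regular and there is an almost huge cardinal above $\mu$, then in some forcing extension $\mu$ is still regular and $\mu^+$ carries a normal $\mu^{++}$-saturated ideal.
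\end{theorem}

The conclusion has been much improved, up to the dense ideals at all successors of regular cardinals of Eskew and Hayut~\cite{EH24}. The hypothesis has not: Eskew~\cite{Eskew} records that above $\omega_1$ the upper bound has never been brought below an almost huge cardinal. The case of $\omega_2$ is Problem~3 in~\cite{AIM}, and Blue, Larson and Sargsyan~\cite{BLS} list saturated ideals among the principles whose true strength is in question.

Almost hugeness is used to get an embedding that sends $\mu^+$ to $\mu^{++}$ in an extension where $\mu^{++}$ is still a cardinal. Baumgartner and Taylor isolated the ideals that produce such embeddings.

\begin{definition}[Baumgartner, Taylor~\cite{BT}]\label{def:presat}
A $\kappa$-complete ideal $\cI$ on $\kappa$ is \emph{presaturated} if it is precipitous and forcing with $\pw(\kappa)/\cI$ preserves the cardinal $\kappa^+$.
\end{definition}

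Every $\kappa^+$-saturated ideal is presaturated. As far as we know, all earlier models with a presaturated ideal on a successor cardinal above $\omega_1$, such as those of Cox and Eskew~\cite{CE}, also start from at least an almost huge cardinal. We show that much less is needed. The notion of $(+2)$-subcompactness is recalled in Subsection~\ref{sub:lc}.

\begin{maintheorem}
Let $\mu$ be an uncountable regular cardinal, and assume $\gch$ at and above $\mu$. Suppose that $\mu<\nu<\delta$, where $\nu$ is $(+2)$-subcompact and $\delta$ is a measurable Woodin cardinal. Then there is a $\mu$-directed closed forcing extension in which $2^\mu=\mu^+$ and $\mu^+$ carries a normal presaturated ideal.
\end{maintheorem}

Under $\gch$, such a $\nu$ exists below any $\delta>\mu$ that is $\delta^{++}$-supercompact. This gives the following.

\begin{corollary}\label{cor:omega2}
If $\zfc$ is consistent with a supercompact cardinal, then $\zfc+\mathrm{CH}$ is consistent with a normal presaturated ideal on $\omega_2$.
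\end{corollary}

\begin{corollary}\label{cor:singular}
If $\zfc$ is consistent with two supercompact cardinals, then it is consistent with a normal presaturated ideal on $\aleph_{\omega+1}$.
\end{corollary}

We do not settle the corresponding problem for saturated ideals. In the model of the Main Theorem $2^{\mu^+}=\delta$, and the ideal does not have the stronger property, defined with antichains, that is also called presaturation in the literature. See Remark~\ref{rem:limits}.

The arguments for $\omega_1$ enlarge a countable model step by step until it catches given antichains. For $\omega_2$ one would like to do this with models that are closed under countable sequences, and that closure is lost at limit steps. We do the catching above the future $\omega_3$, where closure is not needed. Section~\ref{sec:chang} produces closed models that control the cardinals up to $\omega_3$. The way the future $\omega_2$ is chosen there is taken from Eskew and Hayut~\cite[Section~3]{EH18}, and we combine it with Laver's term forcing. Section~\ref{sec:tower} builds a variant of Woodin's stationary tower over these models, following the pattern of his catching argument~\cite[Section~2.5]{Larson}. This tower gives an embedding of the right kind, and it also adds a generic filter for a long product of Cohen forcings. In Section~\ref{sec:coding} we use that product to code the whole tower into subsets of $\omega_2$, so that the embedding comes from an ideal. That section draws on Woodin's idea of altering a generic filter along the range of an embedding (see~\cite{Cummings}) and on Foreman's method of computing quotient algebras~\cite{Duality}. The results above are deduced in Section~\ref{sec:main}.

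\section{Basics}

We work in $\zfc$. This section fixes notation, recalls the large cardinals involved, and defines the forcing that will add the ideal.

\subsection{Notation}

Stronger conditions are smaller. A poset is \emph{$\chi$-closed} if descending sequences of length less than $\chi$ have lower bounds. The conditions of $\Col(\kappa,\rho)$ are the functions from ordinals below $\kappa$ into $\rho$. A generic filter consisting of functions is identified with its union. A set $a\subseteq\pw(D)$ is \emph{stationary} if for every $F\colon D^{<\omega}\to D$ some member of $a$ is closed under $F$. We use Fodor's lemma for this notion freely.

The next two facts are standard; see~\cite{Cummings}.

\begin{fact}\label{fact:absorb}
If $\mu$ is regular, $\chi^{<\mu}=\chi$, and $\bS$ is a separative $\mu$-closed poset of size at most $\chi$, then $\Col(\mu,\chi)\times\bS$ is forcing equivalent to $\Col(\mu,\chi)$.
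\end{fact}

\begin{fact}\label{fact:quotient}
Let $\dot g$ be a $\bQ$-name for a $V$-generic filter on $\bP$, and let $g$ be its value under some $V$-generic filter on $\bQ$. Let $\bQ/g$ be the set of $q\in\bQ$ that do not force $r\notin\dot g$ for any $r\in g$. Then every $V[g]$-generic filter on $\bQ/g$ generates a $V$-generic filter on $\bQ$ under which $\dot g$ has value $g$.
\end{fact}

\subsection{Large cardinals}\label{sub:lc}

A cardinal $\nu$ is \emph{$(+2)$-subcompact} if for every $A\subseteq H(\nu^{++})$ there are $\alpha<\nu$, $\bar A\subseteq H(\alpha^{++})$ and an elementary embedding
\[
e\colon(H(\alpha^{++}),\in,\bar A)\longrightarrow(H(\nu^{++}),\in,A)
\]
with critical point $\alpha$ and $e(\alpha)=\nu$. Both $\alpha$ and $\nu$ are then inaccessible. Suppose that $\delta$ is $\delta^{++}$-supercompact and $\gch$ holds on a final segment of the cardinals that starts below $\delta$. Then $\delta$ is a measurable Woodin cardinal and a limit of $(+2)$-subcompact cardinals; see~\cite[Section~3]{EH18} for the last assertion. Forcing of size less than $\delta$ preserves that $\delta$ is a measurable Woodin cardinal. We use Woodin cardinals in the following form; see~\cite{Larson}.

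\begin{fact}\label{fact:woodin}
Let $\delta$ be Woodin and $\cD\subseteq V_\delta$. Unboundedly many $\gamma<\delta$ have the following property. For every $\eta<\delta$ there is an ultrapower embedding $j\colon V\to N$, by an extender in $V_\delta$ with critical point $\gamma$, such that $j(\gamma)>\eta$, $N^\gamma\subseteq N$, $V_\eta\subseteq N$ and $j(\cD)\cap V_\eta=\cD\cap V_\eta$.
\end{fact}

\subsection{The forcing \texorpdfstring{$\bP(D)$}{P(D)} and Chang models}

We refer to the following assumptions as $(*)$:
\[
\begin{gathered}
\mu\text{ is regular and uncountable},\qquad \kappa=\mu^+=2^\mu,\\
\nu>\kappa\text{ is inaccessible},\qquad \rho=\nu^+=2^\nu,\qquad \lambda=\rho^+=2^\rho.
\end{gathered}
\]
Assume $(*)$. For a set $D$, let $\bC(D)$ consist of the partial functions from $D\times\rho$ to $2$ of size at most $\nu$. We call the elements of $D$ \emph{rows} and those of $\rho$ \emph{columns}. Set
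\[
\bP(D)=\Col(\kappa,\rho)\times\bC(D).
\]
This poset is $\kappa$-directed closed, weakly homogeneous and $\lambda$-c.c., and it forces $\lambda=\kappa^+$. Call a set \emph{small} if it has size at most $\rho$. If $x$ is small then so is $\bP(x)$, and each maximal antichain of $\bP(D)$ is contained in $\bP(x)$ for some small $x\subseteq D$.

\begin{definition}\label{def:chang}
A \emph{Chang model} is a set $Y\prec H(\lambda)$ such that
\begin{enumerate}
\item $Y\cap\kappa$ is an ordinal in the interval $(\mu,\kappa)$, and $\ot(Y\cap\lambda)=\kappa$;
\item $Y^{<\mu}\subseteq Y$;
\item there is a \emph{$Y$-generic} filter on $\bP(\lambda)$, that is, a filter on $\bP(\lambda)\cap Y$ meeting every maximal antichain of $\bP(\lambda)$ that belongs to $Y$.
\end{enumerate}
We write $S$ for the set of Chang models.
\end{definition}

Since $\rho\in Y$, clause (1) implies that $|Y\cap\rho|=\mu$. By G\"odel pairing, clause (3) also holds for $\bP(\lambda\times\lambda)$.

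\section{Chang models from a subcompact cardinal}\label{sec:chang}

Throughout this section $\mu$ is an uncountable regular cardinal, $\gch$ holds at and above $\mu$, and $\nu>\mu$ is $(+2)$-subcompact. Put $\rho=\nu^+$ and $\lambda=\nu^{++}$. For inaccessible $\alpha$, let $\bD(\alpha)$ consist of the partial functions from $\alpha^{++}\times\alpha^+$ to $V_\alpha$ of size at most $\alpha$. For inaccessible $\alpha\in(\mu,\nu)$, let
\[
\bA_\alpha=\Col(\mu,\alpha^+)\times\bD(\alpha).
\]
This poset is $\mu$-directed closed, $\alpha^{++}$-c.c.\ and of size $\alpha^{++}$. It forces $(*)$ with $\kappa=\alpha^{++}$.

\begin{theorem}\label{thm:chang}
There is an inaccessible $\alpha\in(\mu,\nu)$ such that $\bA_\alpha$ forces $S$ to be stationary in $\pw(H(\lambda))$.
\end{theorem}

\begin{proof}
Suppose not. For each $\alpha$ choose $a_\alpha\in\bA_\alpha$ and a name $\dot F_\alpha$ such that $a_\alpha$ forces that $\dot F_\alpha$ is a function from $H(\lambda)^{<\omega}$ to $H(\lambda)$ under which no Chang model is closed. For each finite tuple $\vec\tau$ of $\bA_\alpha$-names in $H(\lambda)$, choose a name $F(\alpha,\vec\tau)\in H(\lambda)$ that $a_\alpha$ forces to equal $\dot F_\alpha(\vec\tau)$. Let $A\subseteq H(\lambda)$ code $\mu$ and $F$, and let
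\[
e\colon(H(\alpha^{++}),\in,\bar A)\longrightarrow(H(\lambda),\in,A)
\]
be given by $(+2)$-subcompactness. Then $\mu<\alpha$ and $e(\alpha^+)=\rho$. We keep this $\alpha$ fixed, write $\kappa=\alpha^{++}$, and set
\[
X=\{e(f)(\alpha): f\in H(\alpha^{++})\text{ is a function with domain }\alpha\}.
\]

\begin{claim}\label{clm:hull}
We have $X\prec(H(\lambda),\in,A)$, $X^\alpha\subseteq X$ and $\ran(e)\cup\alpha^+\subseteq X$. Moreover $|X\cap\rho|=\alpha^+$, $X\cap\kappa\in\kappa$ and $\ot(X\cap\lambda)=\kappa$.
\end{claim}
\begin{proof}
Elementarity follows as in \L o\'s's theorem, because $H(\alpha^{++})$ is closed under $\alpha$-sequences. Constant functions give $\ran(e)\subseteq X$. Given $\langle f_i:i<\alpha\rangle$, the function $f(\xi)=\langle f_i(\xi):i<\xi\rangle$ satisfies $e(f)(\alpha)=\langle e(f_i)(\alpha):i<\alpha\rangle$. So $X^\alpha\subseteq X$. In particular $\pw(\alpha)\subseteq X$, and hence $\alpha^+\subseteq X$. Every element of $X\cap\rho$ comes from a function $f\colon\alpha\to\alpha^+$, so $|X\cap\rho|=\alpha^+$. It follows that $X\cap\kappa\in\kappa$ and that $|X\cap\gamma|\le\alpha^+$ for all $\gamma\in X\cap\lambda$. Since $e[\kappa]\subseteq X\cap\lambda$, the order type of $X\cap\lambda$ is $\kappa$.
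\end{proof}

Let $a=g\times c\subseteq\bA_\alpha$ be generic with $a_\alpha\in a$, and let $Y=X[a]$. Then $Y\prec H(\lambda)^{V[a]}$, and $Y$ is closed under $\dot F_\alpha^a$. Every antichain of $\bA_\alpha$ in $X$ is a subset of $X$, so $Y\cap\lambda=X\cap\lambda$. Since $\bA_\alpha$ is $\mu$-closed, $Y^{<\mu}\subseteq Y$. We reach a contradiction by finding a $Y$-generic filter on $\bP(\lambda)$ in $V[a]$.

Work in $V$. Let $\bS$ consist of the functions from ordinals below $\kappa$ into the set of nice $\bA_\alpha$-names for elements of $\rho$, ordered by extension. Then $\bS\in X$ and $|\bS|=\rho$. For $s\in\bS$, let $s^a(i)=s(i)^a$. For $d\in\bD(\nu)$, let $d^a$ be the function on $\dom(d)$ that takes the value $1$ at $z$ if $d(z)$ is a name with value $1$, and the value $0$ otherwise. Thus $(s^a,d^a)$ is a condition of $\bP(\lambda)$ in $V[a]$.

Let $\dot\cA\in X$ be a name for a maximal antichain of $\bP(\lambda)$. Define
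\[
E_{\dot\cA}=\{(s,d)\in\bS\times\bD(\nu):\ \Vdash (s^{\dot a},d^{\dot a})\text{ extends an element of }\dot\cA\}.
\]
This set is open. To see that it is dense, fix $(s,d)$ and take a name for a common extension of $(s^{\dot a},d^{\dot a})$ and an element of $\dot\cA$. By the $\kappa$-c.c., we may pad this extension with zeros so that the domains of its two coordinates are a fixed ordinal below $\kappa$ and a fixed set of size at most $\nu$ in $V$. Nice names for the new values then extend $(s,d)$ to a member of $E_{\dot\cA}$.

\begin{claim}\label{clm:transfer}
The set $e[c]$ meets every dense open subset of $\bD(\nu)$ that is definable over $H(\lambda)^V$ from a parameter in $X$.
\end{claim}
\begin{proof}
Let the set be defined by $\varphi(\cdot,e(f)(\alpha))$. Let $\Xi$ be the set of $\xi<\alpha$ such that $\varphi(\cdot,f(\xi))$ defines over $H(\alpha^{++})^V$ a dense open subset of $\bD(\alpha)$. Then $\alpha\in e(\Xi)$. As $\bD(\alpha)$ is $\alpha^+$-closed, some $d\in c$ lies in all these dense sets. By elementarity $\varphi(e(d),e(f)(\xi))$ holds for all $\xi\in e(\Xi)$, and in particular for $\xi=\alpha$.
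\end{proof}

By Claim~\ref{clm:hull}, $\bS\cap X$ is a separative $\mu$-closed poset of size $\alpha^+$, and it remains so in $V[c]$. By Fact~\ref{fact:absorb}, $V[c][g]$ contains a $V[c]$-generic filter $T$ on $\bS\cap X$. For $\dot\cA$ as above, the set
\[
\{s\in\bS\cap X:(s,d)\in E_{\dot\cA}\text{ for some }d\in e[c]\}
\]
lies in $V[c]$, and it is dense in $\bS\cap X$. Indeed, given $s\in\bS\cap X$, Claim~\ref{clm:transfer} provides $d\in e[c]$ such that $(s',d)\in E_{\dot\cA}$ for some $s'\le s$, and by elementarity $s'$ can be found in $X$. So $T\times e[c]$ meets every $E_{\dot\cA}$. Therefore the directed set $\{(s^a,d^a):s\in T,\ d\in e[c]\}\subseteq Y$ generates a $Y$-generic filter.
\end{proof}

\section{A tower of narrow models}\label{sec:tower}

In this section and the next, we assume that $(*)$ holds, that $S$ is stationary, and that $\delta>\lambda$ is a measurable Woodin cardinal. Let $\Gamma$ be the set of inaccessible cardinals in $(\lambda,\delta)$, let $\theta=\delta^+$, and fix a normal measure $\cU$ on $\delta$. We define the tower in Subsection~\ref{sub:narrow}, show in Subsection~\ref{sub:catch} that $\mu$ many dense sets can be caught at once, and describe the generic extension in Subsection~\ref{sub:generic}.

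\subsection{Narrow models and charts}\label{sub:narrow}

\begin{definition}
Let $\chi\in\Gamma\cup\{\delta,\theta\}$. A set $X\prec V_\chi$ is \emph{narrow in $V_\chi$} if $\lambda\in X$, $X\cap H(\lambda)\in S$, and $X$ is covered by at most $\mu$ many sets $K\in X$ with $|K|\le\lambda$.
\end{definition}

A narrow model has size $\kappa$, since $|X\cap K|\le|X\cap\lambda|$ for each such $K$. If $X$ is narrow and $\gamma\in X\cap(\Gamma\cup\{\delta\})$, then $X\cap V_\gamma$ is narrow in $V_\gamma$. The union of an increasing chain of at most $\mu$ narrow models with the same intersection with $H(\lambda)$ is narrow.

\begin{lemma}\label{lem:narrow}
\leavevmode
\begin{enumerate}
\item\label{it:lift} Suppose that either $D=H(\lambda)$ and $b=S$, or $D=V_\gamma$ for some $\gamma\in\Gamma$ and $b$ is a stationary set of narrow submodels of $V_\gamma$. For every $z\in V_\theta$ there is a narrow $X\prec V_\theta$ with $z,D\in X$ and $X\cap D\in b$.
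\item\label{it:amalg} Let $X$ be narrow in $V_\theta$ and $\gamma\in X\cap\Gamma$. Let $Y$ be narrow in $V_\gamma$ and closed under all functions $V_\gamma\to V_\gamma$ that belong to $X$. Then
\[
X(Y)=\{f(y): f\in X,\ \dom(f)=V_\gamma,\ y\in Y\}
\]
is narrow in $V_\theta$, contains $X$, and satisfies $X(Y)\cap V_\gamma=Y$.
\item\label{it:end} Let $X$ be narrow in $V_\theta$ with $\cU\in X$, and let $\xi\in\bigcap(\cU\cap X)$. Then $\xi\in\Gamma$, and
\[
X[\xi]=\{f(\xi):f\in X,\ \dom(f)=\delta\}
\]
is narrow in $V_\theta$, contains $X\cup\{\xi\}$, and satisfies $X[\xi]\cap V_\xi=X\cap V_\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Expand $V_\theta$ by a well-order and by constants for $z$, $D$ and $\lambda$. Choose $Y\in b$ whose Skolem hull $X$ satisfies $X\cap D=Y$. Let $F_n$, for $n<\omega$, be the unary Skolem functions. Then $X=\bigcup_nF_n[Y]$. The model $Y$ is covered by at most $\mu$ sets $K\in X$ of size at most $\lambda$; when $D=H(\lambda)$, the single set $H(\lambda)$ will do. The sets $F_n[K]$ belong to $X$ and cover it.

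(2) Since $V_\theta$ is closed under $\delta$-sequences, the usual argument gives $X\subseteq X(Y)\prec V_\theta$. The closure of $Y$ gives $X(Y)\cap V_\gamma=Y$. Let $K$ and $K'$ range over covers of $X$ and $Y$. The sets $\{f(y):f\in K,\ y\in K'\cap\dom(f)\}$, where only functions $f$ are considered, belong to $X(Y)$ and cover it.

(3) Elementarity and narrowness are proved as in (2). Clearly $\xi\in\Gamma$ and $X\cap V_\delta\subseteq V_\xi$. If $f\in X$ and $f(\xi)\in V_\xi$, then $\{\xi':f(\xi')\in V_{\xi'}\}\in\cU$. By normality, $f$ is constant on a set in $\cU\cap X$, so $f(\xi)\in X$.
\end{proof}

Narrowness lets us map the ordinals of a model into $\lambda\times\lambda$ in a way that the model sees locally.

\begin{definition}
Let $X$ be narrow in $V_\chi$ and let $\gamma\le\chi$. A \emph{chart for $X$ on $\gamma$} is an injection $\sigma\colon X\cap\gamma\to X\cap(\lambda\times\lambda)$ such that
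\begin{enumerate}
\item $\ran(\sigma)\subseteq\xi\times\lambda$ for some $\xi\in X\cap\lambda$;
\item for every small $x\subseteq\gamma$ with $x\in X$, there is a function $s\in X$ that agrees with $\sigma$ on $x\cap X$.
\end{enumerate}
\end{definition}

If $\gamma\in X$ is inaccessible and above $\lambda$, then $X$ and $X\cap V_\gamma$ have the same charts on $\gamma$.

\begin{lemma}\label{lem:chart}
Let $X$ be narrow in $V_\chi$ and let $\gamma\in X$ be an ordinal, possibly $0$. Every chart for $X$ on $\gamma$ extends to a chart on $\chi$, and hence to a chart on any ordinal between $\gamma$ and $\chi$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a chart on $\gamma$, with bound $\xi$. Take a cover $\langle K_i:i<\mu\rangle$ of $X$ as in the definition of narrowness. By adding to $K_i$ all elements of its small members, we may assume that every small $x\in X$ is a subset of some $K_i$. Choose injections $e_i\colon K_i\to\lambda$ in $X$. For $\zeta\in X\cap[\gamma,\chi)$, let
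\[
\sigma(\zeta)=(\xi+i,\,e_i(\zeta)),\qquad\text{where $i$ is least such that }\zeta\in K_i.
\]
The extended map is injective and has bound $\xi+\mu\in X$.

It remains to check clause (2) for a small $x\in X$ with $x\subseteq[\gamma,\chi)$. Choose $i_0<\mu$ with $x\subseteq K_{i_0}$, and a bijection $t\colon|x|\to x$ in $X$. Each partial function $e_i\circ t$ belongs to the Chang model $X\cap H(\lambda)$, which is closed under sequences of length less than $\mu$. So $\langle e_i\circ t:i\le i_0\rangle\in X$. The required function $s$ is definable from this sequence, $t$ and $\xi$.
\end{proof}

\begin{definition}\label{def:tower}
A condition of $\bT$ is a triple $p=(\gamma_p,a_p,\sigma_p)$, where $\gamma_p\in\Gamma$, $a_p$ is a stationary set of narrow submodels of $V_{\gamma_p}$, and $\sigma_p$ assigns to each $X\in a_p$ a chart $\sigma_p^X$ on $\gamma_p$.

Let $X$ be narrow and let $\sigma$ be a chart for $X$ on an ordinal $\ge\gamma_p$. We say that $(X,\sigma)$ \emph{satisfies} $p$ if
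\[
X\cap V_{\gamma_p}\in a_p\qquad\text{and}\qquad\sigma\supseteq\sigma_p^{X\cap V_{\gamma_p}}.
\]
We let $q\le p$ if $\gamma_q\ge\gamma_p$ and $(X,\sigma_q^X)$ satisfies $p$ for all $X\in a_q$. We also adjoin a trivial largest condition. A pair $(X,\sigma)$ \emph{catches} $\cD\subseteq\bT$ if it satisfies some $r\in\cD\cap X$.
\end{definition}

Note that $\bT\subseteq V_\delta$. By Lemmas~\ref{lem:narrow}(\ref{it:lift}) and~\ref{lem:chart}, nontrivial conditions exist, and each $p$ has an extension $q$ with $\gamma_q$ any prescribed element of $\Gamma$ above $\gamma_p$. Replacing $a_p$ by a stationary subset, with the same charts, also extends $p$. We call this \emph{shrinking} $p$.

\subsection{Catching dense sets}\label{sub:catch}

\begin{lemma}\label{lem:onestep}
Let $\cD\subseteq\bT$ be dense, and let $X$ be narrow in $V_\theta$ with $\cD,S,\delta\in X$. Let $\gamma_0\in X\cap\Gamma$, and let $\sigma$ be a chart for $X$ on $\gamma_0$. Then there are a narrow $X^*\supseteq X$ with $X^*\cap V_{\gamma_0}=X\cap V_{\gamma_0}$ and a chart $\sigma^*\supseteq\sigma$ for $X^*$ on $\delta$ such that $(X^*,\sigma^*)$ catches $\cD$.
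\end{lemma}
\begin{proof}
For $\gamma\in\Gamma$, let $\gamma^*$ be the next element of $\Gamma$. Suppose that $Z$ is narrow in $V_{\gamma^*}$ with $\gamma\in Z$, that $\beta\in Z\cap\Gamma\cap\gamma$, and that $\tau$ is a chart for $Z$ on $\beta$. A \emph{solution} for $(Z,\beta,\tau)$ is a pair $(Y,r)$ such that
\begin{enumerate}[label=(\roman*)]
\item $Y$ is narrow in $V_\gamma$ and closed under all functions $V_\gamma\to V_\gamma$ in $Z$;
\item $Y\cap V_\beta=Z\cap V_\beta$;
\item $r\in\cD\cap Y$, $\gamma_r>\beta$, $Y\cap V_{\gamma_r}\in a_r$, and $\tau\subseteq\sigma_r^{Y\cap V_{\gamma_r}}$.
\end{enumerate}
Let $B_\gamma$ be the set of $Z$ for which some $(Z,\beta,\tau)$ has no solution.

\begin{claim}\label{clm:bad}
If $\gamma\in\Gamma$ has the property in Fact~\ref{fact:woodin} for $\cD$, then $B_\gamma$ is not stationary.
\end{claim}
\begin{proof}
Suppose that it is. For $Z\in B_\gamma$ choose a witness $(\beta_Z,\tau_Z)$, and extend $\tau_Z$ to a chart $\sigma_p^Z$ on $\gamma^*$. This defines a condition $p=(\gamma^*,B_\gamma,\sigma_p)$. Choose $q\le p$ in $\cD$. Let $j\colon V\to N$ be as in Fact~\ref{fact:woodin} for some $\eta$ with $q\in V_\eta$. Then $q\in j(\cD)$.

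By Lemma~\ref{lem:narrow}(\ref{it:lift}), there is a narrow $X'\prec V_\theta$ with $X'\cap V_{\gamma_q}\in a_q$ that has $q$, $j\rest V_{\gamma^*}$ and $V^N_{j(\gamma)}$ as elements. Put
\[
Z=X'\cap V_{\gamma^*}\qquad\text{and}\qquad Y=X'\cap V^N_{j(\gamma)}.
\]
Since $q\le p$, we have $Z\in B_\gamma$. Since $|Z|<\gamma$, we have $j(Z)=j[Z]$. Also $j$ fixes $S$, $\beta_Z$ and $\tau_Z$.

We check that $N$ regards $(Y,q)$ as a solution for $(j(Z),\beta_Z,\tau_Z)$, with respect to $j(\gamma)$ and $j(\cD)$. We have $Y\prec V^N_{j(\gamma)}$, and $Y\in N$ because $N^\gamma\subseteq N$. If $K$ ranges over a cover of $X'$, then the sets $K\cap V^N_{j(\gamma)}$ belong to $Y$, again by the closure of $N$, and they witness in $N$ that $Y$ is narrow. For $f\in Z$ we have $j(f)\in X'$, so $Y$ is closed under the functions in $j[Z]$ from $V^N_{j(\gamma)}$ to itself. This proves (i). Clauses (ii) and (iii) hold because $Y\cap V_{\gamma_q}=X'\cap V_{\gamma_q}\in a_q$ and $q\le p$.

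By elementarity $(Z,\beta_Z,\tau_Z)$ has a solution in $V$, which is a contradiction.
\end{proof}

By the claim and the elementarity of $X$, there are $\gamma\in X\cap\Gamma$ above $\gamma_0$ and a function in $X$ witnessing that $B_\gamma$ is not stationary. Hence $X\cap V_{\gamma^*}\notin B_\gamma$, so $(X\cap V_{\gamma^*},\gamma_0,\sigma)$ has a solution $(Y,r)$. Let $X^*=X(Y)$. By Lemmas~\ref{lem:narrow}(\ref{it:amalg}) and~\ref{lem:chart}, $\sigma_r^{Y\cap V_{\gamma_r}}$ extends to a chart $\sigma^*$ for $X^*$ on $\delta$, and $(X^*,\sigma^*)$ is as required.
\end{proof}

\begin{lemma}\label{lem:catch}
Let $p\in\bT$, and let $\cD_\eta\subseteq\bT$ be dense for $\eta<\mu$. There is $q\le p$ such that $(X,\sigma_q^X)$ catches $\cD_\eta$ for all $X\in a_q$ and $\eta<\mu$. For any such $q$, each $\cD_\eta\cap V_{\gamma_q}$ is predense below $q$.
\end{lemma}
\begin{proof}
We may assume that $p$ is nontrivial. Let $b$ be the set of narrow $X\prec V_\delta$ having a chart $\sigma$ on $\delta$ such that $(X,\sigma)$ satisfies $p$ and catches every $\cD_\eta$. We first show that $b$ is stationary.

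Fix $F\colon V_\delta^{<\omega}\to V_\delta$. Choose a narrow $X_0\prec V_\theta$ that has $p$, $F$, $S$, $\cU$ and $\langle\cD_\eta:\eta<\mu\rangle$ as elements, and a chart $\sigma_0$ on $\delta$ such that $(X_0,\sigma_0)$ satisfies $p$. Since $\mu\subseteq X_0$, every $\cD_\eta$ is in $X_0$. We build increasing continuous chains $\langle X_\eta:\eta\le\mu\rangle$ and $\langle\sigma_\eta:\eta\le\mu\rangle$, where $X_\eta$ is narrow in $V_\theta$ and $\sigma_\eta$ is a chart for it on $\delta$. We also choose ordinals $\xi_\eta$ so that
\begin{equation}\label{eq:end}
X_{\eta'}\cap V_{\xi_\eta}=X_\eta\cap V_\delta\qquad\text{whenever }\eta<\eta'\le\mu.
\end{equation}

Given $X_\eta$, pick $\xi_\eta\in\bigcap(\cU\cap X_\eta)$. By Lemma~\ref{lem:narrow}(\ref{it:end}), $X_\eta[\xi_\eta]\cap V_{\xi_\eta}=X_\eta\cap V_\delta$. Small subsets of $\xi_\eta$ lie in $V_{\xi_\eta}$, so $\sigma_\eta$ is a chart for $X_\eta[\xi_\eta]$ on $\xi_\eta$. Apply Lemma~\ref{lem:onestep}, with $\gamma_0=\xi_\eta$, to get $(X_{\eta+1},\sigma_{\eta+1})$ catching $\cD_\eta$.

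At a limit $\eta\le\mu$, the union $X_\eta$ is narrow, and we check that $\sigma_\eta$ is a chart. All the models have the same intersection with $\lambda$, which has order type $\kappa>\mu$. So the earlier charts have a common bound. A small $x\subseteq\delta$ in $X_\eta$ belongs to some $X_{\eta_0}$ with $\eta_0<\eta$, and $x\cap X_\eta=x\cap X_{\eta_0}$ by~\eqref{eq:end}. So clause (2) is inherited from $\sigma_{\eta_0}$.

By~\eqref{eq:end}, every condition in $X_\eta$ that is satisfied by $(X_\eta,\sigma_\eta)$ is still satisfied by $(X_\mu,\sigma_\mu)$. Thus $X_\mu\cap V_\delta$ belongs to $b$ and is closed under $F$.

Now let $j_\cU$ be the ultrapower embedding by $\cU$. Its target contains $V_{\delta+1}$, and $j_\cU(\cD_\eta)\cap V_\delta=\cD_\eta$. So $\delta$, the set $b$ and a choice of witnessing charts form a condition of $j_\cU(\bT)$ that has the required property for $j_\cU(p)=p$ and the sets $j_\cU(\cD_\eta)$. By elementarity $q$ exists.

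For the last assertion, let $q'\le q$. For every $X\in a_{q'}$, the pair $(X,\sigma_{q'}^X)$ satisfies some $r\in\cD_\eta\cap V_{\gamma_q}\cap X$. Shrink $q'$ so that $r$ does not depend on $X$. The resulting condition extends $r$.
\end{proof}

\subsection{The generic extension}\label{sub:generic}

Let $G\subseteq\bT$ be $V$-generic. For $\gamma\in\Gamma$, let $G_\gamma$ be the set of $A\in\pw(\pw(V_\gamma))^V$ for which some $q\in G$ with $\gamma_q\ge\gamma$ has $X\cap V_\gamma\in A$ for all $X\in a_q$. Shrinking conditions shows that $G_\gamma$ is a fine $V$-normal ultrafilter, and these ultrafilters project onto one another. As for the usual stationary tower, the direct limit of the ultrapowers gives an elementary embedding $i\colon V\to M$. For $D\in V_\delta$, the function $X\mapsto X\cap D$ represents $i[D]$.

\begin{lemma}\label{lem:closed}
The model $M$ is well-founded and closed under $\mu$-sequences in $V[G]$. The critical point of $i$ is $\kappa$, and $i(\kappa)=\lambda$. In $V[G]$, $\mu$ is regular and $\lambda=\mu^+$.
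\end{lemma}
\begin{proof}
Since $X\cap\kappa\in\kappa$ for narrow $X$, normality shows that the ordinals of $M$ up to $\kappa$ are standard and that $i$ has critical point $\kappa$.

Let $\dot f$ name a $\mu$-sequence of elements of $M$. Let $\cD_\eta$ be the dense set of $r$ for which there is a function $f_r^\eta$ on $a_r$ with $r\Vdash\dot f(\eta)=[f^\eta_r]$. Below any condition take $q$ as in Lemma~\ref{lem:catch}. For $X\in a_q$ and $\eta<\mu$, choose $r(X,\eta)\in\cD_\eta\cap X$ satisfied by $(X,\sigma_q^X)$, and put
\[
g(X)(\eta)=f^\eta_r(X\cap V_{\gamma_r}),\qquad\text{where }r=r(X,\eta).
\]
For each $\eta$, any $q'\le q$ can be shrunk so that $r(X\cap V_{\gamma_q},\eta)$ has a constant value $r$. It then extends $r$ and forces $[g](\eta)=\dot f(\eta)$. So $q$ forces that $[g]$ represents $\dot f$.

In particular $M$ would contain any infinite $\in$-descending sequence of its elements, so it is well-founded. We identify it with its transitive collapse. Since $\ot(X\cap\lambda)=\kappa$ for narrow $X$, we have $i(\kappa)=\ot(i[\lambda])=\lambda$. Thus $\mu$ is regular and $\lambda=\mu^+$ in $M$, and by closure the same holds in $V[G]$.
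\end{proof}

We shall lift a smaller embedding than $i$. Let $U=\{A\in\pw(\pw_\kappa(\rho))^V:i[\rho]\in i(A)\}$, and let
\[
j\colon V\longrightarrow N=\Ult(V,U)
\]
be the ultrapower embedding. The map $\pi([f]_U)=i(f)(i[\rho])$ embeds $N$ into $M$, so we may take $N$ to be transitive. The critical point of $j$ is $\kappa$, we have $j[\rho]\in N$, and $[f]_U=j(f)(j[\rho])$. From now on, ``small'' refers to sets in $V$ of size at most $\rho$ there.

\begin{lemma}\label{lem:local}
We have $j(\kappa)=\lambda$ and $\pw(\mu)^{V[G]}\subseteq N$. If $D$ is small, then $j[D]\in N$, and every $\mu$-sequence in $V[G]$ of elements of $j(D)$ belongs to $N$.
\end{lemma}
\begin{proof}
If $D$ is small and nonempty, then $j[D]=j(f)[j[\rho]]$ for any surjection $f\colon\rho\to D$ in $V$. So $j[D]$ belongs to $N$ and has size at most $\mu$ there. Hence every $\gamma<\lambda$ is below $j(\kappa)=(\mu^+)^N$. As $j(\kappa)\le\pi(j(\kappa))=\lambda$, we get $j(\kappa)=\lambda$.

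The map $\pi$ fixes $\mu$, its subsets, and the ordinals below $(\mu^+)^N=\lambda$. If $\vec A$ enumerates $\pw(\mu)^V$ in type $\kappa$, then $i(\vec A)=\pi(j(\vec A))=j(\vec A)$. So $N$ contains every subset of $\mu$ in $M$, and hence in $V[G]$.

Let $\langle[f_\eta]_U:\eta<\mu\rangle$ be a sequence from $j(D)$, where $f_\eta\colon\pw_\kappa(\rho)\to D$. In $V$ there are at most $\lambda$ such functions, and $\lambda$ is regular in $V[G]$. So all the $f_\eta$ occur in one sequence $\langle f'_\xi:\xi<\rho\rangle\in V$. The function $\xi\mapsto j(f'_\xi)(j[\rho])$ is in $N$, because $j\rest\rho\in N$. Since $|\rho|=\mu$ in $N$, any function $\mu\to\rho$ in $V[G]$ is coded over $N$ by a subset of $\mu$, and so is in $N$. Composing these two functions gives the sequence.
\end{proof}

The charts were built into $\bT$ for the sake of the next proposition.

\begin{proposition}\label{prop:generic}
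In $V[G]$ there is a $V$-generic filter $k\times H$ on $\bP(\delta)$, defined uniformly from $G$.
\end{proposition}
\begin{proof}
In $V$, choose for each $Y\in S$ a $Y$-generic filter $h_Y$ on $\bP(\lambda\times\lambda)$. Consider the set of $r$ such that $r\in h_{X\cap H(\lambda)}$ for $G$-almost all $X$. By fineness and normality it is a filter meeting every maximal antichain in $V$. Write it as $k\times h$.

Let $\sigma(\zeta)=w$ if some $q\in G$ has $\sigma_q^X(\zeta)=w$ for all $X\in a_q$. By the definition of the order on $\bT$ and by normality, $\sigma$ is an injection from $\delta$ into $\lambda\times\lambda$. If $x\subseteq\delta$ is small, apply normality to the functions $s\in X$ given by clause (2) in the definition of a chart. This shows that $\sigma\rest x\in V$.

Define $H\colon\delta\times\rho\to2$ by $H(\zeta,\xi)=h(\sigma(\zeta),\xi)$. A maximal antichain of $\bP(\delta)$ in $V$ is contained in $\bP(x)$ for a small $x$. The map $\sigma\rest x$ induces in $V$ an isomorphism between $\bP(x)$ and the complete suborder $\bP(\sigma[x])$ of $\bP(\lambda\times\lambda)$. So $k\times H$ meets the antichain.
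\end{proof}

\section{Coding the tower into subsets of \texorpdfstring{$\kappa$}{kappa}}\label{sec:coding}

We keep the assumptions and notation of Section~\ref{sec:tower}, and prove the following theorem.

\begin{theorem}\label{thm:coding}
Assume that $(*)$ holds, that $S$ is stationary, and that $\delta>\lambda$ is a measurable Woodin cardinal. Then $\bP(\delta)$ forces that $\kappa=\mu^+=2^\mu$, that $\lambda=\kappa^+$, and that there is a normal precipitous ideal on $\kappa$ whose quotient forcing preserves $\mu$ and $\lambda$.
\end{theorem}

The assertions about cardinals hold because $\bP(\delta)$ is $\kappa$-closed and $\lambda$-c.c.\ and collapses $\rho$ to $\kappa$. By homogeneity it suffices to find the ideal in
\[
W=V[k\times H],
\]
where $k\times H$ is given by Proposition~\ref{prop:generic}. We shall lift $j$ to $W$ so that one column of the image of $H$ records the generic filters used for the lift. The proof has three steps.

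\step{Step 1. The forcing that lifts $j$.}
Work in $V[G]$. The posets $\bC(x)$ and $\bP(x)$ are always those of $V$. Let $\rho^*=\sup j[\rho]$. Since $j[\rho]$ has size $\mu$ in $N$, we have $\rho^*<j(\rho)$. For small $x\subseteq\delta$, let
\[
m_x=\bigcup\{j(r):r\in\bC(x),\ r\subseteq H\}.
\]
This is the union of a directed family of at most $\mu$ conditions of $j(\bC(x))$. By Lemma~\ref{lem:local} the family is in $N$, so $m_x\in j(\bC(x))$. The columns of each $r\in\bC(\delta)$ are bounded in $\rho$, so $j(r)$ uses only columns below $\rho^*$.

Similarly $j\circ k\colon\kappa\to j(\rho)$ is in $N$, and it is a condition of $j(\Col(\kappa,\rho))$. Let $\bK$ be the set of its extensions in that poset. By Lemma~\ref{lem:local}, $\bK$ is $\lambda$-closed in $V[G]$.

A \emph{code} is a $\mu$-sequence $s\in V[G]$ of functions from $\pw_\kappa(\rho)$ to $\bC(\delta)$, each of which is in $V$. Each such function is in $V_\delta$. For a code $s$, let
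\[
p_s=\bigcup_{\eta<\mu}[s(\eta)]_U.
\]
In $V$, call a pair $(t,\dot s)\in V_\delta$ a \emph{label} if $t\in\bT$ and $\dot s$ is a $\bT$-name. Fix in $V$ a function $\ell$ from $\delta$ onto the set of labels that takes each value unboundedly often.

\begin{definition}
The poset $\bJ\in V[G]$ consists of the partial functions $p$ from $j(\delta)\times j(\rho)$ to $2$, ordered by extension, such that
\begin{enumerate}[label=(J\arabic*)]
\item\label{J1} $p=p_s$ for some code $s$;
\item\label{J2} $p$ is compatible with $j(r)$ for every $r\in\bC(\delta)$ with $r\subseteq H$;
\item\label{J3} if $\zeta<\delta$, $p(j(\zeta),\rho^*)=1$ and $\ell(\zeta)=(t,\dot s)$, then $t\in G$, $\dot s^G$ is a code, and $p_{\dot s^G}\subseteq p$.
\end{enumerate}
\end{definition}

Clause~\ref{J1} says that $p$ is a union of at most $\mu$ conditions of $j(\bC(\delta))$. All three clauses pass to unions of chains of length at most $\mu$. So $\bK\times\bJ$ is $\lambda$-closed in $V[G]$, and Lemma~\ref{lem:closed} shows that
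\begin{equation}\label{eq:preserve}
\bQ=\bT*(\dot\bK\times\dot\bJ)\quad\text{preserves $\mu$ and $\lambda$.}
\end{equation}

\begin{lemma}\label{lem:lift}
Let $K\times J\subseteq\bK\times\bJ$ be $V[G]$-generic, and regard $K$ and $J$ as functions. The conditions of $j(\bP(\delta))$ contained in $(K,J)$ form an $N$-generic filter that contains $j[k\times H]$. Hence $j$ extends to an elementary embedding $j^*\colon W\to N[K\times J]$ with $j^*(k)=K$ and $j^*(H)=J$.
\end{lemma}
\begin{proof}
Let $\cA\in N$ be a maximal antichain of $j(\bP(\delta))$. It is represented by a function on the small set $\pw_\kappa(\rho)$ whose values are maximal antichains. So $\cA\subseteq j(\bP(x))$ for some small $x\subseteq\delta$, which we may take to contain any prescribed small set.

Let $(w,p)\in\bK\times\bJ$, and let $p_x$ be the restriction of $p$ to the rows in $j(x)$. By~\ref{J1} and Lemma~\ref{lem:local}, $p_x\in j(\bC(x))$. Since $j[x]\in N$, clause~\ref{J2} shows that
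\[
r_0=p_x\cup m_x\cup\{((j(\zeta),\rho^*),0):\zeta\in x,\ (j(\zeta),\rho^*)\notin\dom(p)\}
\]
is also a condition of $j(\bC(x))$. Choose $(w',r)\le(w,r_0)$ in $j(\bP(x))$ below an element of $\cA$.

We claim that $p'=p\cup r$ belongs to $\bJ$. It is a function, because $r$ extends $p_x$ and has its rows in $j(x)$. Clause~\ref{J1} is clear. If $r'\in\bC(\delta)$ and $r'\subseteq H$, then the part of $j(r')$ with rows in $j(x)$ is contained in $m_x\subseteq r$. This gives~\ref{J2}. If $j(\zeta)\in j(x)$, then $\zeta\in x$, so $p'$ has no new entry $1$ at a place $(j(\zeta),\rho^*)$. This gives~\ref{J3}.

By density, the filter meets $\cA$, and $J\supseteq m_x$ for every small $x$. Finally $K\supseteq j\circ k$, and $j(r)=j\circ r$ for $r\in\Col(\kappa,\rho)$. So the filter contains $j[k\times H]$.
\end{proof}

\step{Step 2. Reading the generic filter off subsets of $\kappa$.}
Since $\bP(\delta)$ is $\kappa$-closed, $k[\beta]\in\pw_\kappa(\rho)^V$ for every $\beta<\kappa$. For $\zeta<\delta$ and $F\colon\pw_\kappa(\rho)\to\Col(\kappa,\rho)$ in $V$, define in $W$
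\[
A_{\zeta,F}=\{\beta<\kappa:H(\zeta,\sup k[\beta])=1\text{ and }F(k[\beta])\subseteq k\}.
\]
As $K\rest\kappa=j\circ k$, we have $j^*(k)[\kappa]=j[\rho]$. Therefore
\begin{equation}\label{eq:read}
\kappa\in j^*(A_{\zeta,F})\quad\Longleftrightarrow\quad J(j(\zeta),\rho^*)=1\ \text{ and }\ [F]_U\subseteq K.
\end{equation}

\begin{lemma}\label{lem:mark}
For every $q\in\bQ$ there are $q'\le q$, $\zeta$ and $F$ such that
\begin{enumerate}
\item $q'$ forces that $\kappa\in j^*(A_{\zeta,F})$;
\item every $V$-generic filter on $\bQ$ for which $\kappa\in j^*(A_{\zeta,F})$ contains $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $q=(t,\dot w,\dot p)$. Choose $t_0\le t$ and $F$ with $t_0\Vdash\dot w=[F]_U$. Let $\dot s_0$ be a name for a code with $t_0\Vdash\dot p=p_{\dot s_0}$, and let $\cD_\eta$ be the dense set of conditions deciding $\dot s_0(\eta)$. By Lemma~\ref{lem:catch}, there is $t'\le t_0$ such that each $\cD_\eta\cap V_{\gamma_{t'}}$ is predense below $t'$. The decisions made by these conditions define a name $\dot s\in V_\delta$ with $t'\Vdash\dot s=\dot s_0$. Fewer than $\delta$ values are possible for the entries of $\dot s$, so there is $\gamma<\delta$ such that $t'$ forces all rows of $\dot p$ to lie below $j(\gamma)$.

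Choose $\zeta\ge\gamma$ with $\ell(\zeta)=(t',\dot s)$. Let $\dot p'$ name $\dot p\cup\{((j(\zeta),\rho^*),1)\}$. Then $t'$ forces $\dot p'\in\dot\bJ$. Indeed, the row $j(\zeta)$ is new, the column $\rho^*$ plays no role in~\ref{J2}, and~\ref{J3} holds at $\zeta$ by the choice of label. By~\eqref{eq:read}, $q'=(t',\dot w,\dot p')$ satisfies (1).

For (2), suppose that the right side of~\eqref{eq:read} holds. Some condition $p$ in the generic filter on $\bJ$ has $p(j(\zeta),\rho^*)=1$. By~\ref{J3}, $t'\in G$ and $\dot p^G=p_{\dot s^G}\subseteq p$, so $\dot p^G$ is in that filter. Since $t'\in G$, we also have $t\in G$ and $\dot w^G=[F]_U\subseteq K$. So the generic filter contains $q$.
\end{proof}

\step{Step 3. The ideal.}
In $W$, let $\bQ'=\bQ/(k\times H)$ as in Fact~\ref{fact:quotient}. Every $W$-generic filter on $\bQ'$ yields an embedding $j^*$ with domain $W$, by Lemma~\ref{lem:lift}. Define a Boolean homomorphism $\Phi$ from $\pw(\kappa)^W$ to the regular open algebra of $\bQ'$ by
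\[
\Phi(A)=\|\kappa\in j^*(A)\|,
\]
and let $\cI$ be its kernel. Since $j^*$ is forced to have critical point $\kappa$, the ideal $\cI$ is proper, uniform, $\kappa$-complete and normal.

We show that the range of $\Phi$ is dense. Let $q\in\bQ'$, and take a $W$-generic filter on $\bQ'$ containing $q$. The conditions $q'$ that Lemma~\ref{lem:mark} provides for extensions of $q$ form a set in $V$ that is dense below $q$. So the filter contains one of them, with associated $\zeta$ and $F$. By clause (1) of the lemma $\Phi(A_{\zeta,F})\neq0$, and by clause (2) $\Phi(A_{\zeta,F})\le q$.

Thus $\Phi$ induces a dense embedding of $\pw(\kappa)/\cI$ into the regular open algebra of $\bQ'$. The generic extensions of $W$ by $\pw(\kappa)/\cI$ are therefore generic extensions of $V$ by $\bQ$, and by~\eqref{eq:preserve} they preserve $\mu$ and $\lambda$. In such an extension the generic ultrafilter is $\{A:\kappa\in j^*(A)\}$. The map $[f]\mapsto j^*(f)(\kappa)$ embeds the generic ultrapower of $W$ into the transitive class $N[K\times J]$, so $\cI$ is precipitous. This completes the proof of Theorem~\ref{thm:coding}.\qed

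\section{The main theorems}\label{sec:main}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of the Main Theorem]
Let $\alpha$ be given by Theorem~\ref{thm:chang}, and force with $\bA_\alpha$. In the extension $(*)$ holds, $S$ is stationary, and $\delta$ is still a measurable Woodin cardinal. Now force with $\bP(\delta)$ and apply Theorem~\ref{thm:coding}. Both forcings are $\mu$-directed closed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:omega2}]
We may assume $\gch$, since it can be forced while preserving supercompactness~\cite{Menas}. If $\delta$ is supercompact, then by Subsection~\ref{sub:lc} the Main Theorem applies with $\mu=\omega_1$. The forcing adds no reals, so $\mathrm{CH}$ is preserved.
\end{proof}

For the remaining corollary we use the following case of Foreman's duality theorem~\cite{Duality}. Let $\cI$ be a normal precipitous ideal on $\kappa$, and let $\mathbb R$ be a $\kappa$-c.c.\ poset. Then $\mathbb R$ forces that the ideal $\bar\cI$ generated by $\cI$ is normal and precipitous. Moreover $\mathbb R*\pw(\kappa)/\bar\cI$ is forcing equivalent to $\pw(\kappa)/\cI*j_\cI(\mathbb R)$, where $j_\cI$ is the generic ultrapower embedding.

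\begin{proof}[Proof of Corollary~\ref{cor:singular}]
Let $\mu<\delta$ be supercompact, and assume $\gch$. Make the supercompactness of $\mu$ indestructible by $\mu$-directed closed forcing~\cite{Laver}. This preparation has size $\mu$, so it preserves the supercompactness of $\delta$ and $\gch$ at and above $\mu$. The proof of the Main Theorem now gives a model in which $\mu$ is measurable, $2^\mu=\mu^+=\kappa$, and $\kappa$ carries a normal precipitous ideal $\cI$ whose quotient preserves $\mu$ and $\lambda=\kappa^+$.

Let $\mathbb R$ be Prikry forcing with interleaved collapses and a guiding generic filter, turning $\mu$ into $\aleph_\omega$. It is $\mu$-centered, since conditions with the same stem are compatible. So $\mathbb R$ forces $\kappa=\aleph_{\omega+1}$ and $\lambda=\aleph_{\omega+2}$. As $j_\cI(\mu)=\mu$, the poset $j_\cI(\mathbb R)$ is also $\mu$-centered, and hence preserves $\lambda$. By duality, $\bar\cI$ is presaturated.
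\end{proof}

\begin{remark}\label{rem:limits}
The ideal $\cI$ of Theorem~\ref{thm:coding} is not saturated. In fact its quotient changes cofinalities above $\lambda$. If $X$ is narrow and $\lambda^+\in X$, then the suprema of the sets $K\cap\lambda^+$, for $K$ in a cover of $X$, are cofinal in $X\cap\lambda^+$. So $(\lambda^+)^V$, which is regular in $W$, has cofinality at most $\mu$ in $V[G]$. It follows that some $\mu$-sequence of ordinals in the generic extension is not covered by a set of size $\kappa$ in $W$, and $\cI$ fails the antichain form of presaturation. The two forms agree when $2^\kappa=\kappa^+$ (see~\cite{BT}), but in $W$ we have $2^\kappa=\delta$.
\end{remark}

\begin{remark}
The subcompact cardinal is used only to make $S$ stationary. The rest of the argument needs a measurable Woodin cardinal. We do not know whether a presaturated ideal on $\omega_2$ can be obtained below a Woodin limit of Woodin cardinals, as the ideals of~\cite{MS} can.
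\end{remark}

\begin{thebibliography}{99}

\bibitem{AIM} \emph{Problem session notes}, AIM Workshop on Descriptive Inner Model Theory, June 2014, compiled by P.~Stinchcombe.

\bibitem{BT} J.~E. Baumgartner and A.~D. Taylor, Saturation properties of ideals in generic extensions.~II, \emph{Trans. Amer. Math. Soc.} 271 (1982), 587--609.

\bibitem{BLS} D.~Blue, P.~B. Larson and G.~Sargsyan, The failure of square at all uncountable cardinals is weaker than a Woodin limit of Woodin cardinals, arXiv:2602.13077.

\bibitem{CE} S.~Cox and M.~Eskew, Strongly proper forcing and some problems of Foreman, \emph{Trans. Amer. Math. Soc.} 371 (2019); arXiv:1612.01572.

\bibitem{Cummings} J.~Cummings, Iterated forcing and elementary embeddings, in \emph{Handbook of Set Theory}, Springer, 2010, 775--883.

\bibitem{Eskew} M.~Eskew, Comparing forcing approaches to dense ideals, arXiv:2503.00964.

\bibitem{EH18} M.~Eskew and Y.~Hayut, On the consistency of local and global versions of Chang's Conjecture, \emph{Trans. Amer. Math. Soc.} 370 (2018), 2879--2905.

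\bibitem{EH24} M.~Eskew and Y.~Hayut, Dense ideals, arXiv:2410.14359.

\bibitem{ForemanHB} M.~Foreman, Ideals and generic elementary embeddings, in \emph{Handbook of Set Theory}, Springer, 2010, 885--1147.

\bibitem{Duality} M.~Foreman, Calculating quotient algebras of generic embeddings, \emph{Israel J. Math.} 193 (2013), 309--341.

\bibitem{FMS} M.~Foreman, M.~Magidor and S.~Shelah, Martin's Maximum, saturated ideals, and nonregular ultrafilters.~I, \emph{Ann. of Math.} 127 (1988), 1--47.

\bibitem{Kunen} K.~Kunen, Saturated ideals, \emph{J. Symbolic Logic} 43 (1978), 65--76.

\bibitem{Larson} P.~B. Larson, \emph{The Stationary Tower}, University Lecture Series 32, Amer. Math. Soc., 2004.

\bibitem{Laver} R.~Laver, Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing, \emph{Israel J. Math.} 29 (1978), 385--388.

\bibitem{Menas} T.~K. Menas, Consistency results concerning supercompactness, \emph{Trans. Amer. Math. Soc.} 223 (1976), 61--91.

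\bibitem{MS} R.~Mohammadpour and G.~Sargsyan, Dense ideals in forcing extensions of Nairian models, arXiv:2611.28226.

\end{thebibliography}
\end{document}
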